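\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\title[On the stable moduli spaces of odd-dimensional manifolds]{On the stable moduli spaces of odd-dimensional manifolds with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sig}{sig}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
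\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\hq}{/\!\!/}
\newcommand{\bu}{\bullet}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(}\theenumi\textup{)}}

\begin{document}

\begin{abstract}
Galatius and Randal-Williams expressed the stable homology of moduli spaces of even-dimensional manifolds in terms of the cobordism category. We prove an analogue for compact connected smooth manifolds of odd dimension $2n+1\geq 7$, with no restriction on the fundamental group $\pi$. The first result concerns stable tangential structures whose structure map is $(n+1)$-connected: after stabilization by $S^n\times S^{n+1}$, the moduli space has the homology of the fibre of a map from the loop space of the cobordism category to the delooped Grothendieck--Witt space of $\ZZ[\pi]$. The second result removes the connectivity assumption, and so applies to the diffeomorphism group of every such manifold with non-empty boundary.
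\end{abstract}

\maketitle

\section{Introduction}

A bundle of compact smooth $d$-manifolds has a parametrized Pontryagin--Thom map. It takes values in the loop space of the classifying space of the $d$-dimensional cobordism category, which Galatius, Madsen, Tillmann and Weiss \cite{GMTW} identified with the infinite loop space of a Thom spectrum. Index theorems assert that certain invariants of the bundle depend only on this map. One such invariant is the parametrized $A$-theory Euler characteristic of Dwyer, Weiss and Williams \cite{DWW}. B\"okstedt and Madsen \cite{BM} constructed a map from the cobordism category to $A$-theory, and Raptis and Steimle \cite{RS} proved that it extends this characteristic. They also proved that on Genauer's cobordism category of manifolds with boundary \cite{Gen} it becomes the unit map $Q(BO(d)_+)\to A(BO(d))$.

In even dimensions, every stable characteristic class comes from the cobordism category. Let $W$ be a $2n$-manifold with boundary, with a tangential structure $\theta$ whose structure map is $n$-connected, and let $\cM^\theta(W)$ be its moduli space. By the theorems of Madsen and Weiss \cite{MW} and of Galatius and Randal-Williams \cite{GRW14,GRW17}, the Pontryagin--Thom map
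\[
\colim_g\ \cM^\theta\bigl(W\# g(S^n\times S^n)\bigr)\longrightarrow \Omega^\infty_0\MT\theta
\]
is acyclic. The fundamental group is arbitrary, and by varying $\theta$ one obtains the stable homology of all diffeomorphism groups in even dimensions.

In odd dimensions the corresponding statement is false, as Ebert showed \cite{Ebert}. Perlmutter \cite{Per} proved homological stability for connected sums with $S^n\times S^{n+1}$. Hebestreit and Perlmutter \cite{HP} showed that a stable moduli space of highly connected manifolds has the homology of an infinite loop space, and they suggested that Grothendieck--Witt theory should be involved in its description; the algebraic side of this is developed in \cite{CDH,HS}. Ebert and Reinhold \cite{ER} computed the rational cohomology for connected sums of copies of $S^n\times S^{n+1}$ in degrees up to $n-3$. For odd-dimensional manifolds with a free boundary, stabilized by $S^n\times D^{n+1}$, the stable homology was found by Botvinnik and Perlmutter \cite{BP} and by Lobo Fernandes \cite{LF}. For a general manifold with fixed boundary this leaves two questions.
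\begin{enumerate}
\item[(1)] What is the fibre of the Pontryagin--Thom map on the stable moduli space, and how does it depend on the fundamental group?
\item[(2)] Can the stable homology of the diffeomorphism group of an arbitrary odd-dimensional manifold be described in homotopy theoretic terms?
\end{enumerate}

We answer both questions in dimensions $2n+1\geq7$. Let $\theta\colon B\to BO$ be a stable tangential structure. Let $M$ be a compact connected $\theta$-manifold of dimension $2n+1$ with non-empty boundary and fundamental group $\pi$, and suppose first that $M\to B$ is $(n+1)$-connected. Self-intersections of spheres in $M\times[0,1]$ define a form parameter $\Gamma\subset\ZZ[\pi]$. Let $\GW(\ZZ[\pi],\Gamma)$ be the group completion of the groupoid of nonsingular $(-1)^{n+1}$-quadratic forms with this parameter. The intersection forms of self-bordisms of $M$ give a map
\begin{equation}\label{eq:intro}
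\Omega^\infty_{[M]}\MT\theta_{2n+1}\longrightarrow B\,\GW(\ZZ[\pi],\Gamma),
\end{equation}
defined on the path components that belong to the bordism class of $M$. In Theorem \ref{thm:main} we show that the Pontryagin--Thom map lifts to an acyclic map from
\[
\colim_g\ \cM^\theta\bigl(M\# g(S^n\times S^{n+1})\bigr)
\]
to a path component of the fibre of \eqref{eq:intro}. Thus the answer to Question (1) is the Grothendieck--Witt space of the group ring. One consequence has no counterpart in even dimensions: a finite fundamental group can produce stable rational classes, in any positive even degree, which do not come from the cobordism category (Corollary \ref{cor:lens}).

Question (2) is answered in Theorem \ref{thm:general}, where $M$ and the structure map are arbitrary. In particular this covers $B\Diff_\partial(M\# g(S^n\times S^{n+1}))$. The stable moduli space again maps acyclically to a fibration with fibre $\GW(\ZZ[\pi],\Gamma)$. The base is now a colimit of the spaces $\Omega^\infty\MT\theta_{2n+1}$ over a category of Moore--Postnikov stages. This category takes the place of the group of self-equivalences of a single stage that occurs in even dimensions.

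As in \cite{RS}, the argument passes through manifolds with boundary. We consider $(2n+2)$-dimensional bordisms that start at $M$ and whose other end is free to move. In Theorem \ref{thm:bordisms} we identify a stable moduli space of such bordisms, up to an acyclic map, with the product
\[
Q\bigl((B_{2n+2})_+\bigr)\times\GW(\ZZ[\pi],\Gamma).
\]
The first coordinate is the lift of the $A$-theory Euler characteristic through the unit map which is studied in \cite{RS}. The second is the intersection form modulo its radical. So these two invariants are independent, and together they account for all stable characteristic classes. To prove this we allow handles to be attached in families, and we replace the projection onto the nonsingular quotient of the intersection form by an arbitrary map to a nonsingular form. By attaching handles such a map can be made surjective, and by removing handles it can be made split injective. The first description is the moduli space we want, and the second is the product.

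Several techniques are borrowed. Spaces of manifolds with surgery data go back to \cite{MW}. The resolutions by discs and dual spheres, the treatment of handles of high index and the use of Moore--Postnikov stages follow \cite{GRW17,GRW18}. The quadratic forms are those of Wall \cite{Wall} and of Kreck's modified surgery \cite{Kreck}.

\subsection*{Organization of the paper}
Section 2 introduces the cobordism categories and moduli spaces and states the known results that we use. Section 3 associates a quadratic form to a bordism and defines the map \eqref{eq:intro}. Section 4 studies manifolds with surgery data. Section 5 contains the proofs of the main theorems, and Section 6 discusses a special case, an example and the limits of the results. Three general lemmas are proved in Appendix A.

\section{The cobordism categories $\cC$ and $\cC^\partial$}

Throughout the paper $n\geq3$ and $m=n+1$. We work in the $\infty$-category of spaces, so limits, colimits, fibres and orbit spaces $X\hq G$ are the homotopy invariant ones. A moduli space of manifolds with extra data is the disjoint union, over diffeomorphism types, of the orbit spaces of the spaces of data under the diffeomorphism groups.

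A map is \emph{acyclic} if its fibres have the integral homology of a point. Equivalently, it induces isomorphisms on homology with all local coefficients on the target. Acyclic maps are closed under composition, base change and colimits, and $g$ is acyclic if $f$ and $gf$ are. If $f\colon X\to X'$ is acyclic, then $\pi_1(f)$ is onto with perfect kernel, and every map from $X$ to a space with solvable fundamental groups factors through $X'$ in an essentially unique way. See \cite{HH}.

\subsection{Their homotopy types}
Let $\theta\colon B\to BO$ be a fibration with $B$ pointed and path connected. A \emph{$\theta$-structure} on a manifold is a lift of its stable tangent bundle to $B$, and this lift is called the \emph{structure map}. The base point turns stable framings into $\theta$-structures. We call \emph{standard} the structures obtained in this way on submanifolds of codimension zero in Euclidean space and on their boundaries. Let $\theta_d\colon B_d\to BO(d)$ be the pullback of $\theta$, and let $\MT\theta_d$ be the Thom spectrum of $-\theta_d^*\gamma_d$.

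We write $\cC$ for the category of $(2n+1)$-dimensional $\theta$-cobordisms between closed manifolds, and $\cC^\partial$ for the category of $2m$-dimensional $\theta$-cobordisms between manifolds with boundary. Taking the free boundary is a functor $\partial\colon\cC^\partial\to\cC$.

\begin{thm}[Galatius--Madsen--Tillmann--Weiss \cite{GMTW}, Genauer \cite{Gen}]\label{thm:GMTW}
The Pontryagin--Thom construction gives equivalences $B\cC\simeq\Omega^{\infty-1}\MT\theta_{2n+1}$ and $B\cC^\partial\simeq\Omega^{\infty-1}\Sigma^\infty(B_{2m})_+$. They identify $B\partial$ with the second map in the cofibre sequence
\[
\MT\theta_{2m}\to\Sigma^\infty(B_{2m})_+\to\MT\theta_{2n+1}.
\]
\end{thm}

Fix a $2n$-disc $L$ with the standard structure. Let $\cC_L$ be the version of $\cC$ in which the objects contain $L$ and the morphisms contain the \emph{strip} $L\times[0,1]$. Let $\cD\subset\cC_L$ be the subcategory of those cobordisms which are $(n-1)$-connected relative to their incoming boundary.

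\begin{thm}[Galatius--Randal-Williams {\cite[Corollary 2.17, Theorem 3.1]{GRW14}}]\label{thm:morphisms}
The map $B\cD\to B\cC$ is an equivalence.
\end{thm}

In \cite{GRW14} the condition is imposed at the outgoing boundary. The two versions correspond under reversal of cobordisms.

\subsection{Moduli spaces of manifolds and of bordisms}
Until Subsection \ref{ss:general} we fix a compact connected $\theta$-manifold $M$ of dimension $2n+1$, with boundary $P\neq\varnothing$, whose structure map is $m$-connected. We also fix disjoint discs $L$ and $\Delta$ in one component of $P$.

Let $\cU$ be the moduli space of compact $\theta$-manifolds $U$ with boundary $P$ and $n$-connected structure map. Let $\cN$ be the moduli space of $\theta$-bordisms $N$, relative to $P$, from $M$ to a variable manifold $U$, such that $(N,M)$ and $(N,U)$ are $n$-connected. It is equivalent to require that $N\to B$ be $m$-connected and that $U\in\cU$. We write $\cN(U)$ for the fibre of $\partial\colon\cN\to\cU$ over $U$. By surgery below the middle dimension \cite{Kreck}, it is non-empty if and only if $U$ is $\theta$-bordant to $M$.

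Remove a small disc from the collar of $U$, next to $L$. Then $U$ becomes a morphism $P\to S^{2n}$ of $\cC_L$, and $N$ becomes a morphism $M\to D^{2n+1}$ of $\cC^\partial$ lying over it. Let $\Psi$ and $\Psi^\partial$ be the spaces of paths between these objects in $B\cC$ and $B\cC^\partial$. We obtain the square of Pontryagin--Thom maps
\[
\xymatrix{
\cN\ar[r]\ar[d]_\partial & \Psi^\partial\simeq Q((B_{2m})_+)\ar[d]\\
\cU\ar[r] & \Psi\simeq\Omega^\infty\MT\theta_{2n+1}.}
\]
Let $\Psi^\partial_U$ be the fibre of the right-hand map over the image of $U$. By Theorem \ref{thm:GMTW} it is empty unless $U$ is $\theta$-bordant to $M$, and in that case it is a copy of $\Omega^\infty\MT\theta_{2m}$. The map $\cN(U)\to\Psi^\partial_U$ is the Pontryagin--Thom map for manifolds with the fixed boundary $M\cup_PU$.

\begin{thm}[Galatius--Randal-Williams {\cite[Theorem 1.5]{GRW17}}]\label{thm:GRW}
The induced map to $\Psi^\partial_U$ from the mapping telescope of $\cN(U)$ under connected sum with $S^m\times S^m$ is acyclic.
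\end{thm}

\subsection{Stabilization}
Put $T=S^n\times S^{n+1}$. We use two operations on $\cN$, both with standard $\theta$-structures:
\begin{itemize}
\item $\sv$ is the boundary connected sum with $S^m\times D^m$. On $\cU$ it is the connected sum with $T$.
\item $\sw$ is the interior connected sum with $S^m\times S^m$. It acts trivially on $\cU$.
\end{itemize}
A third operation $\sh$ will act only on quadratic forms. We perform $\sv$ and $\sw$ at the removed disc, so they are given by composition with endomorphisms of $D^{2n+1}$. Performing several operations at disjoint places gives an action of the free $E_3$-algebra $\cS$ on $\sv,\sw,\sh$ on all spaces in the square above.

For a set $S$ of generators let $\cS_S$ be the free $E_3$-algebra on $S$. For a space $X$ with an action of $\cS_S$ put
\[
X[S^{-1}]=X\otimes_{\cS_S}\Omega B\cS_S .
\]
This is the universal space under $X$ on which $S$ acts by equivalences. Because of the $E_3$-structure, each generator acts by a natural equivariant map, the actions of the other generators pass to $X[S^{-1}]$, and localizations at different generators commute.

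\begin{lem}\label{lem:loc}
\begin{enumerate}
\item Localization preserves colimits and acyclic maps.
\item If $S$ acts by equivalences on $Z$ and $Z'$, then $(X\times_ZZ')[S^{-1}]\simeq X[S^{-1}]\times_ZZ'$.
\item Let $X_\infty$ be the mapping telescope of the product of the elements of $S$. Then $X_\infty\to X[S^{-1}]$ is acyclic. An equivariant map that induces an equivalence of telescopes induces an equivalence of localizations.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) holds for any two-sided bar construction. The space $X[S^{-1}]$ is the fibre of $X\hq\cS_S\to B\cS_S$, and $Z'\to Z$ is a base change of $Z'\hq\cS_S\to Z\hq\cS_S$. This gives (ii). For $X=\cS_S$, the first claim of (iii) is the group completion theorem in the form proved in \cite{RW}, and the general case follows by applying $X\otimes_{\cS_S}-$. The second claim holds because $X\to X_\infty$ becomes an equivalence after localization.
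\end{proof}

\section{The quadratic form of a bordism}

\subsection{Quadratic forms}
Let $\pi=\pi_1B$ and let $R=\ZZ[\pi]$, with the involution twisted by the orientation character. Homology groups of manifolds and of $B$ have coefficients in $R$. Put $\varepsilon=(-1)^m$ and $\Gamma_{\min}=\{a-\varepsilon\bar a\mid a\in R\}$.

Let $N$ be a connected $2m$-dimensional $\theta$-manifold with fundamental group $\pi$. An element of $\pi_{m+1}(B,N)$ determines a regular homotopy class of immersions $S^m\times D^m\to N$ with standard $\theta$-structure. Counting intersections and self-intersections gives an $\varepsilon$-hermitian form $\lambda$ on $\pi_{m+1}(B,N)$ and a quadratic refinement $\mu$ with values in $R/\Gamma_{\min}$ \cite[Theorems 1.1 and 5.2]{Wall}. For $N=U\times[0,1]$ the form $\lambda$ vanishes. So $\mu$ is additive on $\pi_{m+1}(B,U)$, and its image is $\Gamma(U)/\Gamma_{\min}$ for a form parameter $\Gamma(U)\subset R$ in the sense of \cite{Bak}. We put $\Gamma=\Gamma(M)$.

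By a \emph{form} we mean a finitely generated stably free $R$-module $H$ with an $\varepsilon$-hermitian form $\lambda$ and a quadratic refinement $\mu\colon H\to R/\Gamma$. A \emph{morphism} of forms is a homomorphism that preserves $\lambda$ and $\mu$; it need not be injective. A form is \emph{nonsingular} if $\lambda\colon H\to H^*$ is an isomorphism. Every form comes from a sesquilinear form, and therefore admits a split injective morphism to a sum of hyperbolic planes.

Let $\cF$ be the groupoid of nonsingular forms, with the orthogonal sum, and let
\[
\GW=\GW(R,\Gamma)=\Omega B\cF
\]
be its group completion. We let $\sv$ act trivially on $\cF$, and we let $\sw$ and $\sh$ add a hyperbolic plane. Since hyperbolic forms are cofinal, $\cF[\sh^{-1}]\simeq\GW$.

\subsection{Admissible manifolds}
Let $N\in\cN$ have free boundary $U$. By Poincar\'e duality the homology of $(N,M)$ is concentrated in degree $m$. So $H(N):=H_m(N,M)$ is finitely generated and stably free, and $\pi_m(N,U)\cong H(N)^*$. The triples $(B,N,M)$ and $(B,N,U)$ give exact sequences
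\begin{gather}
\pi_{m+1}(B,M)\to\pi_{m+1}(B,N)\to H(N)\to0,\label{eq:seqM}\\
\pi_{m+1}(B,U)\to\pi_{m+1}(B,N)\to H(N)^*\to\pi_m(B,U)\to0.\label{eq:seqU}
\end{gather}
By \eqref{eq:seqM} and the definition of $\Gamma$, the pair $(\lambda,\mu)$ descends to $H(N)$ and makes it a form. The middle map of \eqref{eq:seqU} is induced by $\lambda$.

\begin{defn}
A manifold $U\in\cU$ is \emph{admissible} if it is $\theta$-bordant to $M$, the module $\pi_m(B,U)$ is finitely generated and stably free, and $\Gamma(U)=\Gamma$. We write $\cM\subset\cU$ for the union of the components of admissible manifolds, and $\cN^\ad\subset\cN$ for its preimage.
\end{defn}

\begin{lem}\label{lem:form}
Let $N\in\cN(U)$.
\begin{enumerate}
\item The image of $\pi_{m+1}(B,U)$ in $H(N)$ is the radical of $\lambda$. We have $\Gamma\subset\Gamma(U)$, with equality if and only if $\mu$ vanishes on the radical.
\item $U$ is admissible if and only if $H(N)$ has a surjective morphism to a nonsingular form. This form is then $\Lambda(N):=H(N)/\rad$.
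\item $U$ is admissible if and only if $U\#T$ is.
\item The function $\mu$ on $\pi_{m+1}(B,U)$ depends only on the class in $H_{m+1}(B,U)$. If $U$ is admissible, each of its values is attained on an element whose intersection numbers with $\pi_m(B,U)$ are all zero.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:seqU}, the image of $\pi_{m+1}(B,U)$ in $\pi_{m+1}(B,N)$ is the full preimage of the radical. In particular it contains the image of $\pi_{m+1}(B,M)$. This proves (i).

Also by \eqref{eq:seqU}, $\pi_m(B,U)$ is the cokernel of $\lambda\colon H(N)\to H(N)^*$. If the cokernel is stably free, then the radical is a stably free summand. On a complement $\lambda$ is split injective and self-dual, hence an isomorphism. Conversely, if $H(N)/\rad$ is stably free and nonsingular, the cokernel is $\rad^*$. Together with (i) this proves (ii). Part (iii) follows, since $\sv$ adds to $H(N)$ a copy of $R$ with the zero form.

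For (iv), we can compute $\mu$ in $\pi_{m+1}(B,N)\cong H_{m+1}(B,N)$. If $U$ is admissible, each value is attained on $\pi_{m+1}(B,M)$, hence on an element of $\pi_{m+1}(B,U)$ with image zero in $H(N)$. Such an element pairs trivially with $H(N)^*$, which surjects onto $\pi_m(B,U)$.
\end{proof}

In particular $M\#gT$ is admissible for all $g$. By (i) and symmetry, all manifolds with $m$-connected structure map in the bordism class of $M$ have the same form parameter.

\begin{lem}\label{lem:discs}
Let $N\in\cN(U)$, and let finitely many properly embedded $m$-discs in $(N,U)$, in general position, be given.
\begin{enumerate}
\item Any elements $\varphi_1,\dots,\varphi_r\in H(N)^*$ are represented by disjoint embedded discs in $(N,U)$ which miss the given ones.
\item Every form on $H(N)\oplus R^r$ that extends the form $H(N)$ is realized by attaching $r$ handles of index $m$ along $U$. The $j$-th basis vector is represented by the core of the $j$-th handle together with an immersed disc in $N$ which misses the given discs.
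\end{enumerate}
\end{lem}
\begin{proof}
Represent the $\varphi_j\in\pi_m(N,U)$ by framed immersed discs in general position. Since $\pi_1U\cong\pi_1N$, every intersection point can be pushed off the boundary of the discs \cite[Chapter 4]{Wall}. This proves (i).

For (ii), apply (i) to the functionals given by the new basis vectors. By pushing the boundaries of these discs through one another along arcs in $U$, we can give them any prescribed intersection and self-intersection numbers \cite[proof of Theorem 5.8]{Wall}. Attach a handle along the boundary of each disc, with the framing and $\theta$-structure of a mirror image of the disc. The disc and the core form a framed immersed sphere with standard $\theta$-structure, and these spheres have the required form.
\end{proof}

\subsection{The map to Grothendieck--Witt theory}\label{ss:sig}
The space $\cW=\cN(M)$ is a monoid under composition of bordisms, and it acts on $\cN^\ad$ at the incoming end. For $N_1\in\cW$ and $N\in\cN^\ad$, the images of $\pi_{m+1}(B,N_1)$ and $\pi_{m+1}(B,N)$ in $H(N_1\cup N)$ are orthogonal and generate this module. Therefore
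\begin{equation}\label{eq:additive}
\Lambda(N_1\cup N)\cong\Lambda(N_1)\oplus\Lambda(N),
\end{equation}
naturally and associatively. So $\Lambda\colon\cW\to\cF$ is a map of monoids, and $\Lambda\colon\cN^\ad\to\cF$ is equivariant.

Let $Z$ be the path component of $M$ in the fibre of $B\cC^\partial\to B\cC$ over $P$. It is a delooping of $\Omega^\infty\MT\theta_{2m}$. The monoid $\cW$ consists of endomorphisms of $M$ which lie over the identity of $P$, so there is a map $B\cW\to Z$.

\begin{lem}\label{lem:W}
The maps $B\cW\to Z$ and $\cN^\ad[\sw^{-1}]\hq\cW\to\cM$ are acyclic.
\end{lem}
\begin{proof}
For admissible $U$, the space $\Psi^\partial_U$ is a space of paths in $Z$ starting at $M$. So $\Psi^\partial_U\hq\cW$ is the fibre of $B\cW\to Z$. By Theorem \ref{thm:GRW} and Lemma \ref{lem:loc}, it receives an acyclic map from $\cN(U)[\sw^{-1}]\hq\cW$, which is the fibre of the second map. For $U=M$ it also receives an acyclic map from a telescope of the contractible spaces $\cW\hq\cW$. Hence all these spaces are acyclic.
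\end{proof}

Since $B\cF$ has abelian fundamental group, $B\Lambda\colon B\cW\to B\cF$ factors through a map $\sig\colon Z\to B\cF$. Let $\Psi_{[M]}\subset\Psi$ be the union of the components that belong to the bordism class of $M$. The fibration $B\cC^\partial\to B\cC$ has a connecting map $\delta\colon\Psi_{[M]}\to Z$ with fibre $\Psi^\partial$. The composite $\sig\circ\,\delta$ is the map \eqref{eq:intro}.

\begin{defn}\label{def:X}
Let $\cX$ be the fibre of $\sig\circ\,\delta\colon\Psi_{[M]}\to B\cF$. Equivalently, $\cX$ is the fibre of $Z\to B\cC^\partial\times B\cF$, or the orbit space $(\Psi^\partial\times\GW)\hq\Omega Z$.
\end{defn}

The map $\cX\to\Psi_{[M]}$ has fibre $\GW$. In particular $\cX$ has solvable fundamental groups.

\section{Manifolds with surgery data}

\subsection{Handles and tubes}
A \emph{precubical space} $X_\bu$ consists of spaces $X_p$ and face maps $d_i^0,d_i^1\colon X_p\to X_{p-1}$, for $1\leq i\leq p$, which satisfy the identities of the faces of a cube. A $p$-cube has a \emph{bottom} vertex $(0,\dots,0)$ and a \emph{top} vertex $(1,\dots,1)$. The realization $|X_\bu|$, glued from the spaces $X_p\times[0,1]^p$, is the colimit of $X_\bu$. Let $J$ be the realization of the terminal precubical space. If all face maps of $X_\bu$ are equivalences, then $X_0$ is the fibre of $|X_\bu|\to J$.

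Fix an open interval in $\Delta$. A \emph{tether} in $U$ is a normally framed arc that starts at a point of this interval, called its \emph{position}. A \emph{tethered handle} in $N\in\cN$ is an embedding of $D^m\times D^m$ which meets $\partial N$ in $D^m\times S^n\subset U$, together with a tether that ends at a fixed point of $S^n\times S^n$ and otherwise misses the handle. The union is contractible, so its $\theta$-structure is identified with the standard one up to a contractible choice. To \emph{remove} the handle is to replace it by a collar of the attaching region $A=S^n\times D^m$.

The cocore $\{0\}\times D^m$ of a handle represents an element of $H(N)^*$. Let $N_0$ be obtained from $N$ by removing $p$ disjoint handles. By duality and the exact sequence of $(N,N_0,M)$, the bordism $N_0$ lies in $\cN$ if and only if the cocores define a surjection $H(N)\to R^p$. In that case $H(N_0)$ is the kernel.

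Let $\cN_p$ be the moduli space of bordisms $N\in\cN$ with $p$ disjoint tethered handles, at increasing positions, whose removal leaves a bordism in $\cN$. The face map $d_i^1$ forgets the $i$-th handle and $d_i^0$ removes it. So the top vertex is $N$ and the bottom vertex is $N_0$.

For $k=n$ or $k=m$, a \emph{$k$-tube} in $U$ is a tethered embedding of $S^k\times D^{2n+1-k}$, together with a homotopy from its $\theta$-structure to the standard one, fixed at the start of the tether. Let $\cU_p$ be the moduli space of manifolds $U\in\cU$ with $p$ disjoint $n$-tubes at increasing positions. Here $d_i^1$ forgets the $i$-th tube and $d_i^0$ performs surgery on it. The free boundary gives a map $\cN_\bu\to\cU_\bu$. Its fibre over a cube with bottom vertex $U_0$ is $\cN(U_0)$.

The handle and the collar are two morphisms $\varnothing\to A$ of $\cC^\partial$. Let $\Psi^\partial_p$ be the space of paths in $B\cC^\partial$ from $M\sqcup A^{\sqcup p}$ to $D^{2n+1}$. Let $\Psi_p$ be the space of paths in $B\cC$ between the boundaries of these objects. Composition with the two morphisms makes $\Psi^\partial_\bu$ and $\Psi_\bu$ precubical spaces, all of whose face maps are equivalences. Cutting out the handles and tubes gives compatible maps $\cN_\bu\to\Psi^\partial_\bu$ and $\cU_\bu\to\Psi_\bu$, which commute with the action of $\cS$. By Theorem \ref{thm:GRW} and Lemma \ref{lem:loc},
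\begin{equation}\label{eq:fibrewise}
\cN_p[\sw^{-1}]\longrightarrow\cU_p\times_{\Psi_p}\Psi^\partial_p\quad\text{is acyclic for every }p.
\end{equation}

\begin{rem}[Conventions for resolutions]\label{rem:conv}
We will prove several semi-simplicial spaces of embeddings contractible by means of Lemma \ref{lem:cone}. In each case a vertex is an embedding of a thickened \emph{core}, which is a union of spheres, discs and arcs. It may carry a homotopy of $\theta$-structures or some algebraic data, and it has a real position. A simplex is a sequence of disjoint vertices at increasing positions, sometimes subject to a locally constant condition. By shrinking the thickenings, we may require only that the cores be disjoint. This does not change the homotopy type, and it makes the condition open.

Lemma \ref{lem:cone} starts from a simplex $\sigma$ and finitely many vertices $u$, and asks for replacements $u'$ and a cone vertex $c$. We always place the $u'$ after all the given vertices, in the same order as the $u$, and we place $c$ last. This can be arranged by rerouting tethers, or by sliding a point of a sphere past finitely many others. In a mapping telescope, a connected summand is called \emph{fresh} if it is disjoint from everything chosen so far.
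\end{rem}

\subsection{Comparison with the cobordism category}
For a closed $2n$-dimensional $\theta$-manifold $Q$ containing $\Delta$, define $\cU_\bu(Q)$ like $\cU_\bu$, with $Q$ in place of $P$. Put $G(Q)=|\cU_\bu(Q)|$. Let $Y$ be a $\theta$-cobordism from $Q$ to $Q'$ which contains $\Delta\times[0,1]$, and suppose that $(Y,Q)$ is $(n-1)$-connected. Gluing on $Y$ defines a map $G(Y)\colon G(Q)\to G(Q')$.

\begin{prop}\label{prop:invert}
The map $G(Y)$ is an equivalence.
\end{prop}
\begin{proof}
By \cite{WallGC}, $Y$ has a handle decomposition with all indices at least $n$. So we may assume that $Y$ has a single handle, of index $k\geq n$. Call $Y$ \emph{based} if the handle lies in the component of $Y$ that contains $\Delta$. Then $k\leq 2n$. We treat based cobordisms first, and we write $\overline Y$ for the reverse of $Y$.

\emph{Step 1.} If $k=n+1$, then $G(\overline Y)G(Y)\simeq\id$. Indeed, $Y\times[0,1]$ exhibits $Y\cup\overline Y$ as the result of surgery on an $n$-sphere in $Q\times[0,1]$. As $Y$ is based, we can tether this surgery inside $Y\cup\overline Y$, at a position after all the others. This gives maps $\cU_p(Q)\to\cU_{p+1}(Q)$ compatible with the first $p$ pairs of face maps. The last cube coordinate is the homotopy.

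\emph{Step 2.} We treat $k\geq n+1$ by induction. Suppose first that the handle cancels a $(k-1)$-handle, so that $Y'\cup Y$ is a cylinder for some based $Y'$ of index $k-1$. Then $G(Y)$ has a right inverse. It is an equivalence by Step 1 if $k=n+1$, and by the inductive hypothesis for $Y'$ otherwise.

In general, write the handle as $D^j\times D^k$ with $j=2n+1-k\leq n$, so that $S^{j-1}\times D^k\subset Q'$. Resolve $\cU_p(Q')$ by disjoint copies of the cocore. A vertex is a thickened disc $D^j$ in the manifold, disjoint from the tubes, with boundary $S^{j-1}\times\{t\}$, and with its $\theta$-structure identified with that of $D^j\times\{t\}\subset Y$. Its position $t$ lies on a fixed line in $D^k$. A vertex exists at every position, because the structure map is $n$-connected and $2j<2n+1$. By general position it can be chosen disjoint from any finite set of vertices. So by Lemma \ref{lem:cone} the resolution realizes to $\cU_p(Q')$.

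Cutting out the discs identifies the space of $r$-simplices with $\cU_p(Q_r)$. Here $Q_r$ is obtained from $Q'$ by surgery on $r+1$ parallel spheres, and $Q_0=Q$. The $i$-th face map glues back a based $k$-handle $D^j\times B_i$, where $B_0,\dots,B_r\subset D^k$ are small discs. Let $B'$ be a disc which contains $B_i$ and one neighbour $B_{i\pm1}$. Then $D^j\times(B'\smallsetminus(B_i\cup B_{i\pm1}))$ is a $(k-1)$-handle, and $D^j\times B_i$ cancels it. By the first case, all face maps of $G(Q_\bu)$ are equivalences. Hence $G(Q)\to|G(Q_\bu)|\simeq G(Q')$ is an equivalence.

\emph{Step 3.} If $k=n$, then $\overline Y$ has index $n+1$. By Steps 1 and 2, $G(Y)$ is a left inverse of the equivalence $G(\overline Y)$.

\emph{Step 4.} Suppose that $Y$ is not based. Join the component of $Q$ to which the handle is attached to the component of $\Delta$ by a connected sum. This gives a manifold $Q^c$ and a based cobordism $Q^c\to Q$ of index $2n$. If $k=2n+1$, its composite with $Y$ is a cylinder. If $k\leq 2n$, form the connected sum away from the handle. The two handles then commute, and in the other order both are based. In either case $G(Y)$ is an equivalence.
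\end{proof}

\begin{prop}\label{prop:scan}
The map $|\cU_\bu|\to|\Psi_\bu|$ is an equivalence, and the map $|\cN_\bu|\to|\Psi^\partial_\bu|$ is acyclic.
\end{prop}
\begin{proof}
The handles of index at most $n$ in a handle decomposition of $(M,P)$ form a cobordism between $P$ and a manifold $P'$ whose structure map is $n$-connected. This cobordism is $n$-connected relative to $P'$. By Proposition \ref{prop:invert}, we may replace $P$ by $P'$ in the first claim.

For $Q\in\cD$ define $\cU_\bu(P',Q)$ using morphisms $P'\to Q$ of $\cC_L$ with $n$-connected structure map, and define $\Psi_\bu(P',Q)$ using paths that end at $Q$. Cutting out the strip identifies $\cU_\bu(P',Q)$ with $\cU_\bu(\overline{P'}\#Q)$. So both $|\cU_\bu(P',-)|$ and $|\Psi_\bu(P',-)|$ take all morphisms of $\cD$ to equivalences. Their colimits over $\cD$ therefore fibre over $B\cD$, with the values of the functors as fibres. It suffices to show that the map between the colimits is an equivalence.

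Fix $p$, and let $P'_p=P'\#p(S^n\times S^n)$. The complement of the tubes and tethers is a cobordism from $P'_p$ to $Q$. Since $P'_p\to B$ is $n$-connected, the condition on the structure map says exactly that this cobordism lies in $\cD$. So $\cU_p(P',-)$ is the functor $\cD(P'_p,-)$, and its colimit is contractible. The colimit of $\Psi_p(P',-)$ is contractible by Theorem \ref{thm:morphisms}. This proves the first claim.

All face maps of $\Psi_\bu$ and $\Psi^\partial_\bu$ are equivalences. So realizing \eqref{eq:fibrewise} gives an acyclic map
\[
|\cN_\bu|[\sw^{-1}]\to|\cU_\bu|\times_{|\Psi_\bu|}|\Psi^\partial_\bu|\simeq|\Psi^\partial_\bu|.
\]
The operation $\sw$ attaches two handles. If we tether them alongside the strip, at positions after all the others, the two new cube coordinates give a homotopy from $\sw$ to the identity of $|\cN_\bu|$. Hence $|\cN_\bu|[\sw^{-1}]\simeq|\cN_\bu|$.
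\end{proof}

\subsection{Independent tubes in admissible manifolds}
Call $n$-tubes $a_1,\dots,a_p$ in $U$ \emph{independent} if intersection with their cores defines a surjection $\pi_{m+1}(B,U)\to R^p$. Call $m$-tubes $b_1,\dots,b_q$ \emph{independent} if they define a surjection $\pi_m(B,U)\to R^q$. Let $\cM_{p,q}$ be the moduli space of admissible manifolds with $p$ independent $n$-tubes and $q$ independent $m$-tubes, all disjoint and at increasing positions. Put $\cM_p=\cM_{p,0}\subset\cU_p$, and let $\cN^\ad_p\subset\cN_p$ be its preimage.

\begin{lem}\label{lem:adcubes}
A cube in $\cN_p$ with top vertex $N$ and bottom vertex $N_0$ lies in $\cN^\ad_p$ if and only if there is a morphism from $H(N)$ to a nonsingular form which is surjective on $H(N_0)$. In particular $\cN^\ad_\bu$ and $\cM_\bu$ are closed under the face maps.
\end{lem}
\begin{proof}
The cocores define a surjection $H(N)\to R^p$ with kernel $H(N_0)$. On the radical, which is the image of $\pi_{m+1}(B,U)$, it is given by intersection with the tubes. So the tubes are independent if and only if $H(N_0)+\rad=H(N)$. Now apply Lemma \ref{lem:form}(ii).
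\end{proof}

\begin{prop}\label{prop:stability}
Forgetting the tubes is an equivalence $\cM_{p,q}[\sv^{-1}]\to\cM[\sv^{-1}]$. All face maps of $\cM_\bu[\sv^{-1}]$ are equivalences.
\end{prop}
\begin{proof}
Suppose $p>0$. A \emph{dual} of $a_p$ is an embedding of $S^m\times D^n$ which is plumbed to $a_p$ at a point of a fixed arc in its core, and which otherwise misses all the tubes. That point is its position. A dual also comes with an identification of its $\theta$-structure with the one in the model $T$, where $a_p$ is $S^n\times\mathrm{pt}$ and the duals are the spheres $\mathrm{pt}\times S^{n+1}$. Let $\cY_k$ be the moduli space of points of $\cM_{p,q}$ with disjoint duals $t_0,\dots,t_k$, at increasing positions, such that $b_1,\dots,b_q,t_0,\dots,t_k$ are independent. If $p=0$ and $q>0$, define $\cY_k$ in the same way using independent $n$-dimensional duals of $b_q$. In both cases $\cY_\bu$ is augmented over $\cM_{p,q}$.

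\emph{Step 1: the spaces $\cY_k$.} Let $p>0$. A neighbourhood of $a_p\cup t_0$ is a punctured copy of $T$, so $U=T\#U'$, and $U'$ is admissible by Lemma \ref{lem:form}(iii). In the model the other duals are parallel to $t_0$. Sliding them over $t_0$ turns them into $k$ further $m$-tubes in $U'$. The independence conditions in $U$ and $U'$ correspond, because intersection numbers depend only on homology classes and $a_p,t_0$ span the homology of the summand. So $\cY_k\simeq\cM_{p-1,q+k}$. In the same way $\cY_k\simeq\cM_{k,q-1}$ if $p=0$. Under these equivalences, the map $\cY_k\to\cM$ forgets the tubes and then adds a summand $T$. Sliding this summand along the strip shows that adding it is equivariantly homotopic to $\sv$.

\emph{Step 2: the map $|\cY_\bu|\to\cM_{p,q}$ is an equivalence on telescopes.} Its fibre is the semi-simplicial space of duals in $U\#T\#T\#\cdots$, to which we apply Lemma \ref{lem:cone}. Let $u'$ be the connected sum of a parallel copy of $u$ with the sphere of the same dimension in a fresh summand. Use a different summand for each $u$, and put the $u'$ in general position. The other sphere of the summand meets $u'$ once and misses everything else. So the required sequences are simplices, and the $m$-spheres among the tubes, the vertices of $\sigma$ and all the $u'$ are jointly independent.

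It remains to find $c$. Rename as $U$ a finite stabilization which contains the data chosen so far. Let $K$ be the union of the cores of the tubes, of the vertices of $\sigma$ and of all the $u'$, and put $U^\circ=U\smallsetminus K$. Since $K$ has codimension at least $n\geq 3$, we have $\pi_1U^\circ=\pi$. The pieces of $K$ meet in sets of dimension at most $1$. By duality, $H_i(U,U^\circ)=0$ for $i<n$. The module $H_n(U,U^\circ)$ is free on the meridian discs of the $m$-spheres, and $H_m(U,U^\circ)$ is free on those of the $n$-spheres. Independence of the $m$-spheres says that $H_m(B,U)\to H_n(U,U^\circ)$ is onto. Hence $U^\circ\to B$ is $n$-connected.

Suppose $p=0$. The meridian $S^{n-1}$ of $b_q$ then bounds a framed disc in $U^\circ$ with the required $\theta$-structure, and by general position we obtain an embedded dual. Its connected sum with a fresh $S^n$ is a vertex $c$ as required.

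Suppose $p>0$. Let $D$ be the meridian disc of $a_p$ at the position chosen for $c$, and let $s\subset U^\circ$ be its boundary. We claim that some $x\in\pi_{m+1}(B,U)$ has image $[D]\in\pi_m(U,U^\circ)$ and satisfies $\mu(x)=0$. By independence there is an element $x_0$ whose intersection number is $1$ with $a_p$ and $0$ with the other $a_i$. By Lemma \ref{lem:form}(iv) we may assume that $\mu(x_0)=0$. The image of $x_0$ in $H_m(U,U^\circ)$ is the class of $D$. So $[D]$ maps to zero in $H_m(B,U^\circ)\cong\pi_m(B,U^\circ)$, and it lifts to some $x$. The homology class of $x-x_0$ comes from $H_{m+1}(B,U^\circ)$. Since $(B,U^\circ)$ is $n$-connected, $\pi_{m+1}(B,U^\circ)$ surjects onto this group. We can therefore choose $x$ homologous to $x_0$, and then $\mu(x)=0$ by Lemma \ref{lem:form}(iv).

Thus $x$ is represented by the union of $D\times\{1\}$ and a framed immersed disc in $U^\circ\times[0,1]$ with self-intersection number zero. By the Whitney trick we may assume that this disc is embedded. Cutting a small disc out of it and pushing the new boundary to level $0$ gives a framed concordance in $U^\circ$ from a trivially embedded sphere to $s$. By Hudson's theorem \cite{Hudson}, a concordance of codimension at least $3$ is ambient isotopic, relative to one end, to a product.

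Now perform surgery on $s$, using a mirror image of $D$ as the handle. By the above, the trace is diffeomorphic to $(U\times[0,1])\natural(S^m\times D^m)$, relative to a neighbourhood of $K\times[0,1]$. The $\theta$-structure on the summand is standard, because its core sphere has the same $\theta$-structure as the sphere representing $x$. So the surgery turns $U$ into $U\#T$, relative to a neighbourhood of $K$, and we may take $T$ to be the next summand in the telescope. In the surgered manifold, $D$ and a parallel copy of the core of the handle form a dual $c$ of $a_p$ which is otherwise disjoint from $K$. The belt sphere meets $c$ once and misses $K$, so $c$ is independent of the other $m$-spheres. This completes Step 2.

\emph{Step 3.} By Step 2 and Lemma \ref{lem:loc}, $\cM_{p,q}[\sv^{-1}]\simeq|\cY_\bu[\sv^{-1}]|$. Consider the fibres of all the maps $\cM_{p,q}[\sv^{-1}]\to\cM[\sv^{-1}]$, and give them the complexity $p+q$. By Step 1 they satisfy the hypothesis of Lemma \ref{lem:induction}, so they are contractible. This proves the first claim.

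It follows that each $d_i^1$ is an equivalence after localization. Adding a summand $T$, with its $n$-sphere as the $i$-th tube, gives a map $e\colon\cM_{p-1}\to\cM_p$ with $d_i^1e\simeq\sv$ and $d_i^0e\simeq\id$. Hence $e$ and $d_i^0$ are also equivalences after localization.
\end{proof}

\section{The stable moduli spaces}

\subsection{Maps to nonsingular forms}
Let $\cA_p$ be the space of triples $(x,\Lambda,f)$, where $x\in\cN_p$ is a cube with top vertex $N$, where $\Lambda\in\cF$, and where $f\colon H(N)\to\Lambda$ is a morphism. The face maps restrict $f$. We consider two precubical subspaces. The first is $\cI_\bu$, where $f$ is split injective. The second is the subspace where $f$ is surjective on the form of the bottom vertex. By Lemma \ref{lem:adcubes} this is $\cN^\ad_\bu$.

The algebra $\cS$ acts on $\cA_\bu$ as follows. The operation $\sv$ extends $f$ by zero. The operation $\sw$ adds a hyperbolic plane to both $H(N)$ and $\Lambda$, and extends $f$ by the identity. The operation $\sh$ adds a hyperbolic plane to $\Lambda$ only. So $\sv$ and $\sw$ preserve $\cN^\ad_\bu$, while $\sw$ and $\sh$ preserve $\cI_\bu$. Removing the handles which $\sv$ and $\sw$ attach, as in the proof of Proposition \ref{prop:scan}, gives equivariant homotopies
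\begin{equation}\label{eq:homotopies}
\sv\simeq\id\ \text{ on }|\cA_\bu|\text{ and }|\cN_\bu|,\qquad
\sw\simeq\sh\ \text{ on }|\cA_\bu|\text{ and }|\cI_\bu|.
\end{equation}

\begin{lem}\label{lem:sur}
The inclusion $|\cN^\ad_\bu|\to|\cA_\bu|$ is an equivalence.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:flow}. Fix a cube $(x,\Lambda,f)$ with top vertex $N$ and bottom vertex $N_0$. A vertex $u$ of the fibre of the resolution is a block of new handles, attached along $n$-tubes in the free boundary of $N_0$ which miss those of $x$. It comes with an extension of $f$ to a morphism $H(N\cup u)\to\Lambda$ which is surjective on $H(N_0\cup u)$. Disjoint vertices $u_0,\dots,u_k$ form a simplex if these extensions combine to a morphism on $H(N\cup u_0\cup\dots\cup u_k)$.

We check the criterion of Lemma \ref{lem:cone}. Let $u'$ consist of handles parallel to those of $u$, with the same values of $f$. By general position we may assume that all the $u'$ are disjoint from each other. The bordism $N\cup u\cup u'$ embeds in $N\cup u$ compatibly with $f$, so the required sequences are simplices.

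Let $N'$ be obtained from $N$ by attaching the handles of $\sigma$ and of all the $u'$. The given extensions combine to a homomorphism $f'\colon H(N')\to\Lambda$, which need not preserve the form. Choose a surjection $g\colon R^r\to\Lambda$ with $r\geq1$. Extend the form of $H(N')$ to $H(N')\oplus R^r$ by using the form pulled back along $g$ on $R^r$, and by setting $\lambda(y,z)=\lambda(f'y,gz)$ for $y\in H(N')$ and $z\in R^r$. By Lemma \ref{lem:discs}(ii) this is realized by a block $c$ of handles, using discs that miss all the cocores in $N'$. So $c$ is attached to $N_0$, and $R^r\subset H(N_0\cup c)$. The homomorphism $(f',g)$ is a morphism on $H'\oplus R^r$ whenever $f'$ is a morphism on $H'\subset H(N')$. Hence $c$ is a cone vertex.
\end{proof}

\begin{lem}\label{lem:inj}
The map $|\cI_\bu|[\sw^{-1}]\to|\cA_\bu|[\sw^{-1}]$ is an equivalence.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:flow} to the telescopes, with the roles of $0$ and $1$ interchanged. Fix a cube $(x,\Lambda,f)$ with top vertex $N$. A vertex $u$ is now a block of $r$ further tethered handles in a stabilization of $N$. Their cocores define a map $\varphi$ to $R^r$, and we require $f$ to be split injective on $\ker\varphi$. Disjoint vertices form a simplex if their cocores, together with those of $x$, define a surjection to the corresponding free module. The same condition is imposed on a single vertex.

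We use the following observation. Let $H$ be the form of a finite stabilization, and let $\varphi\colon H\to R^r$ be a map such that $(f,\varphi)$ is split injective. Let $e_1,\dots,e_r$ be the first basis vectors of $r$ fresh hyperbolic planes, and let $e^*$ be the corresponding coordinates. The kernel of $\varphi+e^*$ is the direct sum of $\{y-\sum_i e_i\varphi_i(y)\mid y\in H\}$ and the span of the remaining new basis vectors. So the stabilized map $f$ is split injective on this kernel. Moreover, adjoining $\varphi+e^*$ to a surjection from $H$ to a free module again gives a surjection.

For a given vertex $u$, the map $(f,\varphi)$ is split injective. Let $u'$ be obtained from parallel copies of its cocores by boundary connected sum with the cocores that represent $e^*$. Use different fresh summands for each $u$, and put the $u'$ in general position. The observation shows that the required sequences are simplices.

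For $c$, let $H$ be the form of a stabilization which contains all the data so far, and choose any split injection $\varphi\colon H\to R^r$ with $r\geq1$. By Lemma \ref{lem:discs}(i), $\varphi+e^*$ is represented by disjoint discs which miss the cocores of $x$, of $\sigma$ and of the $u'$. Thickened and tethered, they form a cone vertex. Now apply Lemma \ref{lem:cone}.
\end{proof}

\begin{lem}\label{lem:alg}
The forgetful map $\cI_p[\sh^{-1}]\to\cN_p\times\GW$ is an equivalence.
\end{lem}
\begin{proof}
For a form $H$, let $\cF(H)$ be the groupoid of nonsingular forms $\Lambda$ with a split injective morphism $f\colon H\to\Lambda$. The fibres of $\cI_p\to\cN_p$ are of this kind. So it suffices to show that $\cF(H)[\sh^{-1}]\to\GW$ is an equivalence for all $H$. If $H$ is nonsingular, passing to orthogonal complements identifies this map with a translation.

In general let $H_k=H\oplus(H^*)^{k+1}$. Here the form vanishes on $(H^*)^{k+1}$, and each copy of $H^*$ pairs with $H$ by evaluation. The form $H_0$ is nonsingular. The groupoids $\cF(H_\bu)$ form a semi-simplicial space augmented over $\cF(H)$. On telescopes, the fibre over $(\Lambda,f)$ is a semi-simplicial set. Its $k$-simplices are the sequences of $k+1$ maps from $H^*$ to a stabilization of $\Lambda$ which extend $f$ to a split injective morphism on $H_k$.

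We apply Lemma \ref{lem:cone}. Put $u'=u+z_u$, where $z_u$ is a split injection of $H^*$ into a fresh hyperbolic summand, on whose image the form vanishes. The required sequences are simplices. Moreover $f$, the vertices of $\sigma$ and all the $u'$ are jointly split injective. The ambient form is nonsingular, so there is a map $c_0$ on $H^*$ which pairs with $f$ by evaluation and is orthogonal to $\sigma$ and to all the $u'$. Give $H^*$ the negative of the form induced by $c_0$, and choose a split injective morphism $z$ from it into a fresh summand. Then $c=c_0+z$ is a cone vertex.

Hence $\cF(H)[\sh^{-1}]\simeq|\cF(H_\bu)[\sh^{-1}]|$. Apply Lemma \ref{lem:induction} to the fibres over $\GW$, with complexity $0$ for nonsingular forms and $1$ for the others.
\end{proof}

\begin{prop}\label{prop:product}
The inclusion and the map $\Lambda$ define an equivalence
\[
|\cN^\ad_\bu|[\sv^{-1},\sw^{-1}]\simeq|\cN_\bu|\times\GW.
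\]
\end{prop}
\begin{proof}
The three lemmas and the homotopies \eqref{eq:homotopies} give equivalences
\begin{align*}
|\cN^\ad_\bu|[\sv^{-1},\sw^{-1}]&\simeq|\cA_\bu|[\sv^{-1},\sw^{-1}]\simeq|\cA_\bu|[\sw^{-1},\sh^{-1}]\\
&\simeq|\cI_\bu|[\sw^{-1},\sh^{-1}]\simeq|\cI_\bu|[\sh^{-1}]\simeq|\cN_\bu|\times\GW.
\end{align*}
All of them are maps over $|\cN_\bu|\times\GW$, on which $\cS$ acts by equivalences.
\end{proof}

\subsection{Bordisms with a free end}

\begin{thm}\label{thm:bordisms}
The Pontryagin--Thom map and the map $\Lambda$ define an acyclic map
\[
\cN^\ad[\sv^{-1},\sw^{-1}]\longrightarrow\Psi^\partial\times\GW\simeq Q((B_{2m})_+)\times\GW(R,\Gamma).
\]
The same holds for the mapping telescope of $\cN^\ad$ under $\sv\sw$.
\end{thm}
\begin{proof}
Let $E$ be the fibre of $|\cN^\ad_\bu|[\sv^{-1},\sw^{-1}]\to J$. The map of the theorem factors as
\[
\cN^\ad[\sv^{-1},\sw^{-1}]\xrightarrow{\ i\ }E\xrightarrow{\ \rho\ }\Psi^\partial\times\GW.
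\]
By Propositions \ref{prop:product} and \ref{prop:scan}, the map $|\cN^\ad_\bu|[\sv^{-1},\sw^{-1}]\to|\Psi^\partial_\bu|\times\GW$ is acyclic. Passing to fibres over $J$ shows that $\rho$ is acyclic.

Put $\widehat{\cM}_p=\cM_p[\sv^{-1}]\times_{\Psi_p}\Psi^\partial_p$. By \eqref{eq:fibrewise} and Lemma \ref{lem:loc}, the maps $\cN^\ad_p[\sv^{-1},\sw^{-1}]\to\widehat{\cM}_p$ are acyclic. By Proposition \ref{prop:stability}, all face maps of $\widehat{\cM}_\bu$ are equivalences. Realizing and passing to fibres over $J$, we obtain an acyclic map $\rho'\colon E\to\widehat{\cM}_0$ such that $\rho'i$ is also acyclic. So $i$ induces isomorphisms on homology with all local coefficients pulled back along $\rho'$.

The kernel of $\pi_1(\rho')$ is perfect, and $\Psi^\partial\times\GW$ has abelian fundamental groups. Hence every local system pulled back along $\rho$ is also pulled back along $\rho'$. It follows that $\rho i$ is acyclic. The last claim follows from Lemma \ref{lem:loc}(iii).
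\end{proof}

\subsection{Highly connected structure maps}
Let $\cM_\infty$ be the mapping telescope of $\cM$ under connected sum with $T$. Its path components are the spaces $\colim_g\cM^\theta(U\#gT)$ for admissible $U$, where $\cM^\theta(U)$ denotes the component of $U$ in $\cM$.

\begin{thm}\label{thm:main}
Let $n\geq3$. Let $M$ be a compact connected $\theta$-manifold of dimension $2n+1$, with non-empty boundary and $(n+1)$-connected structure map. Then the Pontryagin--Thom map lifts to an acyclic map $\cM_\infty\to\cX$. In other words, there is a fibre sequence
\[
\cM_\infty^+\longrightarrow\Omega^\infty_{[M]}\MT\theta_{2n+1}\xrightarrow{\ \sig\circ\,\delta\ }B\,\GW(\ZZ[\pi],\Gamma),
\]
where $+$ denotes the plus construction with respect to the maximal perfect subgroups.
\end{thm}
\begin{proof}
The map of Theorem \ref{thm:bordisms} is $\cW$-equivariant by \eqref{eq:additive}. The action of $\cW$ takes place at the incoming end, so it commutes with that of $\cS$. We obtain maps
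\[
\cM[\sv^{-1}]\longleftarrow\cN^\ad[\sv^{-1},\sw^{-1}]\hq\cW\longrightarrow(\Psi^\partial\times\GW)\hq\cW\longrightarrow\cX
\]
over $\Psi_{[M]}$. The first is acyclic by Lemmas \ref{lem:W} and \ref{lem:loc}. The second is acyclic by Theorem \ref{thm:bordisms}. The third is a base change of $B\cW\to Z$, so it is acyclic by Lemma \ref{lem:W}. Since $\cX$ and $\Psi$ have solvable fundamental groups, the composite to $\cX$ factors through a map $\cM[\sv^{-1}]\to\cX$ over $\Psi_{[M]}$, and this map is acyclic. Finally $\cM_\infty\to\cM[\sv^{-1}]$ is acyclic.
\end{proof}

\subsection{Arbitrary manifolds}\label{ss:general}
Now let $\theta_0\colon B_0\to BO$ be any stable tangential structure, for instance the identity. Let $P$ be a non-empty closed $\theta_0$-manifold of dimension $2n$. We write $\cM^{\theta_0}(P)$ for the moduli space of all compact connected $\theta_0$-manifolds with boundary $P$. For $\theta_0=\id$ this is $\coprod_UB\Diff_\partial(U)$. Let $\cM^{\theta_0}(P)_\infty$ be its mapping telescope under connected sum with $T$.

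For such a manifold $U$, let $U\to B(U)\to B_0$ be the Moore--Postnikov factorization in which the first map is $m$-connected and the second has $n$-truncated fibres. If $B\to B_0$ has $n$-truncated fibres, then lifts of $U\to B_0$ to $B$ are the same as lifts of $B(U)\to B_0$.

\begin{defn}
The $\infty$-category $\cB$ is defined as follows. An object $(B,\beta)$ consists of
\begin{itemize}
\item a factorization $P\to B\to B_0$, with $B$ connected, in which the second map has $n$-truncated fibres;
\item a bordism class $\beta$, relative to $P$, of $B$-manifolds with boundary $P$, which contains a manifold with $m$-connected structure map.
\end{itemize}
We write $\Gamma(\beta)$ for the form parameter of such a manifold. A morphism $(B,\beta)\to(B',\beta')$ is an $n$-connected map $f\colon B\to B'$, under $P$ and over $B_0$, such that $f_*\beta=\beta'$, the module $\pi_m(B',B)$ is finitely generated and stably free, and $f_*\Gamma(\beta)=\Gamma(\beta')$.
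\end{defn}

Any map $B\to B'$ over $B_0$ between such spaces has $n$-truncated fibres, so $\pi_{m+1}(B',B)=0$. For composable morphisms the groups $\pi_m$ therefore form a short exact sequence, and the composite is again a morphism.

For $(B,\beta)\in\cB$, let $\cM(B,\beta)$ and $\Psi(B,\beta)$ be the spaces $\cM$ and $\Psi_{[M]}$ for an $m$-connected representative $M$ of $\beta$. Thus $\Psi(B,\beta)$ is a union of components of $\Omega^\infty\MT\theta_{2n+1}$ for $\theta\colon B\to BO$, and it is a functor on $\cB$.

\begin{thm}\label{thm:general}
Let $n\geq3$. There is an acyclic map
\[
\cM^{\theta_0}(P)_\infty\longrightarrow\colim_{(B,\beta)\in\cB}\cX(B,\beta),
\]
where $\cX(B,\beta)$ is the space of Definition \ref{def:X}. The fibre of the map
\[
\colim_{(B,\beta)\in\cB}\cX(B,\beta)\longrightarrow\colim_{(B,\beta)\in\cB}\Psi(B,\beta)
\]
over a point of $\Psi(B,\beta)$ is $\GW(\ZZ[\pi_1B],\Gamma(\beta))$.
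\end{thm}
\begin{proof}
A lift of $U$ to $B$ is the same as a map $B(U)\to B$. Since $\pi_{m+1}(B,B(U))=0$, the map $\pi_{m+1}(B(U),U)\to\pi_{m+1}(B,U)$ is onto, and $\pi_m(B,U)\cong\pi_m(B,B(U))$. So the lift lies in $\cM(B,\beta)$ if and only if $(B(U),[U])\to(B,\beta)$ is a morphism of $\cB$.

Hence $\cM(-)$ is a functor on $\cB$ with a map to $\cM^{\theta_0}(P)$, and its fibre over $U$ is the functor corepresented by $(B(U),[U])$. A corepresentable functor has contractible colimit. So $\colim_{\cB}\cM(-)\simeq\cM^{\theta_0}(P)$. This equivalence is compatible with stabilization, and therefore also holds for the telescopes. By Theorem \ref{thm:main}, $\cX(B,\beta)$ is the plus construction of $\cM(B,\beta)_\infty$. This makes $\cX(-)$ a functor over $\Psi(-)$, and the first claim follows because acyclic maps are closed under colimits.

For the second claim it suffices to show that each morphism $(B,\beta)\to(B',\beta')$ induces equivalences on the fibres of $\cX\to\Psi$. Let $M$ and $M'$ be $m$-connected representatives, and mark the spaces for $(B',\beta')$ with a prime. The manifold $M$ is admissible for $(B',\beta')$, so we may choose $N_1\in\cN'(M)$. The map $\cN^\ad\to\cN'^{\,\ad}$, $N\mapsto N_1\cup N$, covers the map $\cM\to\cM'$. The argument for \eqref{eq:additive} shows that it adds the fixed form $\Lambda(N_1)$ to $\Lambda(N)$.

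By Theorem \ref{thm:bordisms}, the space $\cX\times_\Psi\Psi^\partial\simeq\Psi^\partial\times\GW$ is the plus construction of $\cN^\ad[\sv^{-1},\sw^{-1}]$, and similarly for the primed spaces. So the induced map $\Psi^\partial\times\GW\to\Psi'^{\,\partial}\times\GW$ is a translation on the second factor. As $\Psi^\partial\to\Psi_{[M]}$ is onto on components, this proves the claim.
\end{proof}

In particular, for every compact connected manifold $M$ of dimension $2n+1\geq7$ with non-empty boundary, $\colim_gB\Diff_\partial(M\#gT)$ maps acyclically to a path component of $\colim_\cB\cX$. A closed manifold is covered by fixing a disc in it.

\section{Concluding Remarks}

\subsection{Orbit spaces}
Suppose that $\pi_{n+1}(B_0,M)=0$. For $B_0=BO$ this holds, for example, when $M$ is a punctured aspherical manifold or space form and $n\equiv2,4,5,6\pmod 8$. Then $B=B(M)$ has $(n-1)$-truncated fibres over $B_0$, and it is the $n$-th Moore--Postnikov stage of every $M\#gT$. The $n$-connected lifts of $M\#gT$ in the class $\beta=[M]$ are admissible, and they form a torsor under the automorphism group $\Aut(B,\beta)$ in $\cB$. So Theorem \ref{thm:main} gives an acyclic map from the stable moduli space of $M$ to a component of
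\[
\cX(B,\beta)\hq\Aut(B,\beta).
\]
This has the same shape as the even-dimensional formula of \cite[Section 1.4]{GRW17}.

\subsection{Classes that do not come from the cobordism category}
Theorem \ref{thm:main} gives a long exact sequence
\[
\cdots\to\pi_{k+1}\MT\theta_{2n+1}\to\GW_k(\ZZ[\pi],\Gamma)\to\pi_k\cM_\infty^+\to\pi_k\MT\theta_{2n+1}\to\cdots.
\]
For finite $\pi$, the rational homotopy groups of $\MT\theta_{2n+1}$ are bounded in terms of the universal cover of $B$. The Grothendieck--Witt groups, in contrast, depend on the representations of $\pi$.

\begin{cor}\label{cor:lens}
Let $n\geq3$ and let $k>0$ be even. There is a constant $C(n,k)$ with the following property. Let $M$ be a punctured $(2n+1)$-dimensional lens space with fundamental group of odd prime order $p$, and let $\theta$ be the structure $B(M)\to BO$. Then the cokernel of
\[
H^k(\Omega^\infty_0\MT\theta_{2n+1};\QQ)\to H^k\bigl(\colim_g\cM^\theta(M\#gT);\QQ\bigr)
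\]
has dimension at least $(p-1)/2-C(n,k)$.
\end{cor}
\begin{proof}
The universal cover of $B(M)$ is the $m$-connected cover of $BO$. So the dimension of $H^{k+1}(\Omega^\infty_0\MT\theta_{2n+1};\QQ)$ is bounded by a constant $C(n,k)$ which does not depend on $p$.

The automorphism group of the hyperbolic form of rank $2g$ over $\ZZ[\pi]$ is an arithmetic subgroup of the product of $U(g,g)^{(p-1)/2}$ with an orthogonal or symplectic group. By Borel's computation of the stable cohomology of such groups \cite{Borel}, $\pi_k\GW$ has rank at least $(p-1)/2$.

Since $B\cF$ is an $H$-space, every rational functional on $\pi_k\GW$ is induced by a class in $H^{k+1}(B\cF;\QQ)$. A subspace of these classes of codimension at most $C(n,k)$ pulls back to zero on the relevant component of $\Psi$. Each class in this subspace gives a class of degree $k$ on the corresponding component of $\cX$, and this class induces the given functional on $\pi_k\GW$. Classes pulled back from $\Psi$ vanish on the fibre $\GW$. The result follows from Theorem \ref{thm:main}.
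\end{proof}

\subsection{What is not covered}
Our results concern the limit $g\to\infty$. To obtain statements for finite $g$ one needs a homological stability theorem, such as that of \cite{Per} for sufficiently connected manifolds. We have used $n\geq3$ to control the complements of $(n+1)$-spheres, and dimensions $3$ and $5$ are not treated. We have considered only stable tangential structures. Finally, the map $\sig$ is constructed as a map of spaces. We have not shown that it is an infinite loop map, nor compared it with the chain-level constructions of \cite{CDH}.

\appendix

\section{Semi-simplicial and precubical lemmas}

Here $|\cdot|$ denotes the thick realization.

\begin{alem}\label{lem:cone}
Let $X_\bu$ be a semi-simplicial space such that $X_0$ is Hausdorff, $X_k$ is an open subspace of $X_0^{k+1}$, and the face maps omit entries. For a simplex $\sigma$, possibly empty, let $\mathrm{Lk}(\sigma)$ be the semi-simplicial set of those $\tau$ for which the concatenation $(\sigma,\tau)$ is a simplex. Suppose that for every $\sigma$ and every finite subcomplex $S\subset\mathrm{Lk}(\sigma)$ there are a vertex $u'$ for each vertex $u$ of $S$, and a vertex $c\in\mathrm{Lk}(\sigma)$, such that
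\[
(\sigma,u_0,\dots,u_i,u_i',\dots,u_k')\qquad\text{and}\qquad(\sigma,u_0',\dots,u_k',c)
\]
are simplices for all $(u_0,\dots,u_k)\in S$ and all $i$. Then $|X_\bu|$ is weakly contractible.
\end{alem}
\begin{proof}
The first family of simplices gives a homotopy from the inclusion of $|S|$ in $|\mathrm{Lk}(\sigma)|$ to the map induced by $u\mapsto u'$. The second gives a nullhomotopy of that map. So every $|\mathrm{Lk}(\sigma)|$ is contractible.

We now argue as in \cite{GRW18}. Let $D_{j,k}\subset X_j\times\mathrm{Lk}(\varnothing)_k$ be the open subspace of pairs $(\sigma,\tau)$ with $\tau\in\mathrm{Lk}(\sigma)$. The map $|D_{j,\bu}|\to X_j$ is a microfibration with contractible fibres, hence a weak equivalence \cite[Corollary 2.9]{GRW18}. So $|D_{\bu,\bu}|\to|X_\bu|$ is a weak equivalence. The linear homotopy in the simplex $(\sigma,\tau)$ shows that it factors, up to homotopy, through the contractible space $|\mathrm{Lk}(\varnothing)|$.
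\end{proof}

\begin{alem}\label{lem:induction}
Consider a family of spaces, each of which is assigned a complexity in $\mathbb N$. Suppose that each member is either contractible, or equivalent to $|X_\bu|$, where all $X_k$ belong to the family and $X_0$ has smaller complexity. Then all members are weakly contractible.
\end{alem}
\begin{proof}
All members are non-empty, by induction on the complexity. Assume that all are $(i-1)$-connected. We show that all are $i$-connected, again by induction on the complexity. If $X_0$ is $i$-connected, then $X_k\to*$ is $(i+1-k)$-connected for every $k$. By \cite[Lemma 2.4]{ERW}, the map from $|X_\bu|$ to the realization of the terminal semi-simplicial space is then $(i+1)$-connected. That realization is contractible.
\end{proof}

Let $X_\bu$ be a precubical space. Let $Y_0\subset X_0$ be a union of components, and let $Y_p\subset X_p$ consist of the cubes whose bottom vertex lies in $Y_0$. Assume that $Y_\bu$ is closed under the face maps. For $r_0,\dots,r_k\geq1$, divide the last coordinates of a $(p+r_0+\dots+r_k)$-cube into $k+1$ consecutive \emph{blocks} of these lengths. Let
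\[
E_{p,k}\subset\coprod_{r_0,\dots,r_k}X_{p+r_0+\dots+r_k}
\]
consist of the cubes such that, for each $j$, the vertex with coordinates $1$ in the $j$-th block and $0$ elsewhere lies in $Y_0$. Setting blocks equal to $0$ makes $E_{p,\bu}$ a semi-simplicial space augmented over $X_p$.

\begin{alem}\label{lem:flow}
If $|E_{p,\bu}|\to X_p$ is an equivalence for every $p$, then so is $|Y_\bu|\to|X_\bu|$.
\end{alem}
\begin{proof}
We may assume that $X_\bu$ is a strict diagram of spaces. The face maps in the first $p$ coordinates make $E_{\bu,k}$ precubical. Let $E'\subset E$ be the part lying over $Y_\bu$. Then $(|E|,|E'|)\to(|X|,|Y|)$ is a weak equivalence of pairs.

A point of $|E|$ is given by $z\in E_{p,k}$, $s\in[0,1]^p$ and $(t_0,\dots,t_k)\in\Delta^k$. At time $\tau\in[0,1]$, send it to the point of the cube $z$ whose first coordinates are $s$, and whose coordinates in the $j$-th block are all equal to $\tau t_j/\max_it_i$. This is compatible with all face maps. It defines a homotopy of maps of pairs which starts at the augmentation. At $\tau=1$ some block is equal to $1$, so the image lies in $|Y|$. Hence all relative homotopy sets of $(|X|,|Y|)$ are trivial.
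\end{proof}

\end{document}
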